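\documentclass{article}
\usepackage{fullpage}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Att}{\mathcal{A}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\title{Kolmogorov's Conjecture on the Global Attractor of the
Two-Dimensional Navier-Stokes Equations Holds for Generic Forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The aim of this paper is to prove that, for a typical steady force, the
dimension of the global attractor of the two-dimensional Navier-Stokes system
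tends to infinity as the viscosity tends to zero. Both the domain and the
force are held fixed. On the torus $\TT^2=\RR^2/2\pi\ZZ^2$ the system reads
\begin{align}
\label{eq:NS}
  \frac{\pd u}{\pd t}+(u\cdot\nabla)u=\nu\Delta u-\nabla \pi+f(\xx)\ ,
  \qquad \dv u=0\ .
\end{align}
Here $\xx=(x_1,x_2)$, $\nu>0$ is the viscosity, $\pi$ is the pressure, and the
force $f$ has zero mean. Until \S\ref{sec:mean} the velocity has zero mean as
well. The vorticity $\omega=\pd_1u_2-\pd_2u_1$ then satisfies
\begin{align}
\label{eq:vort}
  \frac{\pd\omega}{\pd t}+u\cdot\nabla\omega=\nu\Delta\omega+g\ ,
  \qquad u=\nabla^\perp\Delta^{-1}\omega\ ,
\end{align}
where $\nabla^\perp=(-\pd_2,\pd_1)$ and
$g=\pd_1f_2-\pd_2f_1=\sum_{k\in\ZZ^2\setminus0}g_ke^{ik\cdot\xx}$, with
$g_{-k}=\bar g_k$. We always suppose that
$\|g\|_*=\sum_k|k|^2|g_k|$ is finite.

Equation \eqref{eq:vort} has a compact global attractor $\Att(\nu,g)$, whose
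Hausdorff dimension we denote by $\dim\Att(\nu,g)$. The \emph{index} of a
steady solution is the number of eigenvalues with positive real part of the
linearized equation, counted with algebraic multiplicity. A steady solution
of index $n$ has an $n$-dimensional local unstable manifold, and this
manifold lies in the attractor (see \cite{BV,Te}). Hence
\begin{align}
\label{eq:index}
  \dim\Att(\nu,g)\ \geq\ \text{the index of any steady solution of
  \eqref{eq:vort}}\ .
\end{align}

Mattingly and Sinai \cite{MaSi} showed by elementary means that viscosity
dominates the nonlinearity beyond a critical wave number, which grows as
$\nu\to0$. Whether the number of active modes really does grow is an old
question. In his seminar of 1958--59, Kolmogorov conjectured that the
dimension of the attractors increases without bound with the Reynolds number
(see \cite{Ar,AK}). Meshalkin and Sinai \cite{MeSi} and Yudovich \cite{Yu}
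analyzed the sinusoidal force which he proposed as a test case. For the global
attractor, Constantin, Foias and Temam \cite{CFT} proved the upper bound
$CG^{2/3}(1+\log G)^{1/3}$, where $G=\|f\|_{L^2}/\nu^2$ is large. Lower bounds
were found by Babin and Vishik \cite{BV}, who let the torus become longer and
longer, and by Liu \cite{Liu}, who let the wave number of the force grow with
$G$. These bounds concern explicit shear flows driven by special forces. Some
restriction on the force is unavoidable: Marchioro \cite{Mar} proved that for
$g=\sin x_2$ the attractor is one point for every $\nu$. For generic forces,
Foias and Temam \cite{FT} showed that the number of steady solutions at a
given viscosity is finite. Cadiot \cite{Ca} has recently given a
computer-assisted proof of chaos for one sinusoidal force near one value of
the viscosity. None of these results says what happens to a typical force as
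$\nu\to0$.

We shall use two assumptions on $g$. A vector $p\in\ZZ^2$ is \emph{primitive}
if its components are relatively prime. For such a $p$ we write
$g^{(p)}=\sum_{n\neq0}g_{np}e^{inp\cdot\xx}$. The number $\eta\in(0,\frac1{20}]$
below is an absolute constant, fixed in lemma \ref{l:contour}.

\begin{assumption}
\label{a:line}
The vector $p$ is primitive, and
\begin{align*}
  |g_{2p}|<\frac\eta2\,|g_p|\ ,\qquad
  \sum_{n\geq3}|g_{np}|<\frac14\,|g_{2p}|\ ,\qquad
  \im\bigl(g_{2p}\,\bar g_p^{\,2}\bigr)>\frac12\,|g_{2p}|\,|g_p|^2\ .
\end{align*}
\end{assumption}

\begin{assumption}
\label{a:random}
The force is random, with $g_k=g^0_k+\sigma(|k|)\xi_k$. Here $g^0$ is a fixed
real trigonometric polynomial, the $\xi_k$ are standard complex Gaussian
variables, independent apart from the relation $\xi_{-k}=\bar\xi_k$, and
$\sigma$ is a positive function on $[1,\infty)$ such that $t^r\sigma(t)$ is
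nonincreasing for some $r>4$.
\end{assumption}

Assumption \ref{a:line} puts no condition on the modes off the line $\ZZ p$,
and it allows $g^{(p)}$ to be an arbitrarily small part of $g$. Our first
theorem says that this small part nevertheless produces a steady flow of its
own.

\begin{theorem}
\label{thm:line}
There are absolute constants $c_0,C_0>0$ with the following property. Let $g$
and $p$ satisfy assumption \ref{a:line}, and put
\begin{align*}
  M=2+|p|+\frac{1+\|g\|_*}{|g_{2p}|}\ .
\end{align*}
Then for every $\nu\leq M^{-C_0}$ equation \eqref{eq:vort} has a steady
solution $\omega$ of index at least $c_0|p|^2-1$ such that
\begin{align}
\label{eq:close}
  \bigl\|\nu\omega+\Delta^{-1}g^{(p)}\bigr\|_{L^2}
  \leq\frac1{10}\bigl\|\Delta^{-1}g^{(p)}\bigr\|_{L^2}\ .
\end{align}
\end{theorem}

In particular, Marchioro's example is fragile. If we add to $\sin x_2$ two
suitable Fourier modes of arbitrarily small amplitude, the attractor has as
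large a dimension as we please for all small $\nu$.

For the main theorem, let $X$ be any Fr\'echet space of real functions with
zero mean in which the trigonometric polynomials are dense and on which
$\|\cdot\|_*$ is continuous. Examples are $C^\infty$, the Sobolev spaces $H^s$
with $s>3$, and the spaces of analytic functions with norm
$(\sum e^{2\gamma|k|}|g_k|^2)^{1/2}$, $\gamma>0$.

\begin{theorem}
\label{thm:generic}
For every $n$ there is an open and dense set $\mathcal O_n\subset X$ such
that, for each $g\in\mathcal O_n$ and all sufficiently small $\nu$, equation
\eqref{eq:vort} has at least $n$ steady solutions of index at least $n$.
Consequently, for every $g$ in a dense $G_\delta$ subset of $X$,
\begin{align*}
  \lim_{\nu\to0}\ \dim\Att(\nu,g)=\infty\ ,
\end{align*}
and the number of steady solutions also tends to infinity.
\end{theorem}

The same holds with probability one, and with a rate.

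\begin{theorem}
\label{thm:random}
There is an absolute constant $c_1>0$ such that, under assumption
\ref{a:random}, the following holds almost surely. For all sufficiently large
integers $R$ and all $\nu\leq\sigma(2R)^{2C_0}$, equation \eqref{eq:vort} has
at least $c_1R^2$ steady solutions of index at least $c_1R^2$. In particular,
for some $c>0$ and all small $\nu$,
\begin{align*}
  \dim\Att(\nu,g)&\geq c\,\nu^{-1/(C_0r)}
  &&\text{if }\sigma(t)=t^{-r}\ ,\\
  \dim\Att(\nu,g)&\geq c\,\bigl(\log(1/\nu)\bigr)^{2/\beta}
  &&\text{if }\sigma(t)=t^{-r}e^{-\gamma t^\beta},\quad\gamma,\beta>0\ .
\end{align*}
\end{theorem}

These two cases correspond to the algebraic and exponential classes of forces
in \cite{MaSi}. Explicit examples are also easy to give. If
$g=\sum e^{-|k|}\sin(k\cdot\xx)$, the sum being over $k_2>0$, then every long
primitive vector with $p_2>0$ satisfies assumption \ref{a:line}, and theorem
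\ref{thm:line} gives $\dim\Att(\nu,g)\geq c(\log(1/\nu))^2$.

Theorem \ref{thm:line} is proven in \S\ref{sec:line}, and theorems
\ref{thm:generic} and \ref{thm:random} in \S\ref{sec:generic}. In
\S\ref{sec:mean} we let the fluid have a nonzero mean velocity. A different
instability then appears, and a fixed force with only two harmonics gives
$\dim\Att\geq c\nu^{-1/2}$.

Two questions are not settled here. Arnold \cite{Ar} also states Kolmogorov's
conjecture in stronger forms, for minimal attractors, and our results concern
only the global attractor. Also, with zero mean velocity, we do not decide
whether the dimension can be unbounded for a single trigonometric polynomial.

The idea of the proof is as follows. Acting alone, $g^{(p)}$ drives a shear
flow of size $1/\nu$. The rest of the force has zero average along the
streamlines of this flow, so a fast particle hardly feels it. We therefore
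expect a true steady solution close to the shear flow, one for each direction
$p$. The shear flow has wavelength $2\pi/|p|$, and the instability of Meshalkin
and Sinai gives it of the order of $|p|^2$ unstable modes. The difficulty lies
on the lines where the shear flow vanishes, since there the force is not
averaged at all. Assumption \ref{a:line} makes the velocity profile convex at
each of its zeros, and this yields an identity which controls the layers
around these lines. As in \cite{MaSi}, we then exhibit a set $\Omega$ whose
boundary solutions cannot reach. Here the conclusion is drawn from degree
theory.

\section{Proof of Theorem \ref{thm:line}}
\label{sec:line}

We write $A\lesssim B$ if $A\leq M^CB$ with an absolute constant $C$. Since
$M\geq2$, this notation absorbs absolute constants.

We first normalize the problem. Put $P=|p|$ and take the new coordinates
\begin{align*}
  x=p_2x_1-p_1x_2\ ,\qquad y=p\cdot\xx+y_0\ ,
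\end{align*}
where $y_0$ is chosen so that
\begin{align*}
  \frac{g^{(p)}}{2|g_p|}=\sum_{n\neq0}\hat g_ne^{iny}\ ,\qquad \hat g_1=-\frac12\ .
\end{align*}
In these coordinates the torus is a rotated square torus of side $2\pi P$, and
$e^{ik\cdot\xx}$ is a multiple of $e^{i(\alpha x+\beta y)}$ with
\begin{align}
\label{eq:ab}
  \alpha=\frac{k_1p_2-k_2p_1}{P^2}\ ,\qquad\beta=\frac{k\cdot p}{P^2}\ .
\end{align}
For the rest of this section $\nabla$ and $\Delta$ refer to $(x,y)$, integrals
are taken with the normalized measure, and $\|\cdot\|$ is the $L^2$ norm. For a
function $z$ with zero mean we write $u_z=\nabla^\perp\Delta^{-1}z$. Setting
$\omega=2|g_p|w/(\nu P^2)$ and multiplying time by $2|g_p|/(\nu P^2)$, we turn
\eqref{eq:vort} into
\begin{align}
\label{eq:scaled}
  \frac{\pd w}{\pd t}+u_w\cdot\nabla w=\eps\bigl(\Delta w+U'''+h\bigr)\ ,
\end{align}
where
\begin{align*}
  \eps=\frac{\nu^2P^4}{2|g_p|}\leq\nu^2M^5\ ,\qquad
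  U(y)=\sum_{n\neq0}\frac{i\hat g_n}{n^3}e^{iny}\ ,\qquad
  h=\frac{g-g^{(p)}}{2|g_p|}\ .
\end{align*}
If $h=0$, then $w=-U'$ is a steady solution with velocity $(U,0)$. We put
\begin{align*}
  \delta=\eps^{1/3}\ ,
\end{align*}
which is the classical width of a viscous critical layer. We say that $\delta$
is \emph{small} if $\delta\leq M^{-C}$ for a sufficiently large absolute
constant $C$. This is guaranteed by taking $C_0$ large.

We have $\|h\|_{C^2}+\|U\|_{C^5}\lesssim1$. By assumption \ref{a:line},
\begin{align}
\label{eq:nearsin}
  \Bigl|\frac{d^j}{dy^j}\bigl(U(y)-\sin y\bigr)\Bigr|\leq\eta\ ,\qquad 0\leq j\leq3\ .
\end{align}
So $U$ has exactly two zeros $y_1,y_2$ modulo $2\pi$, and $|U(y)|$ is
comparable, with absolute constants, to the distance from $y$ to these zeros.
The last inequality of assumption \ref{a:line} says that
$\im\hat g_2>|\hat g_2|/2$. At a zero of $U$ we have
$|e^{2iy}-1|=2|\sin y|\leq2\eta$, and therefore
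\begin{align}
\label{eq:convex}
  U''=U''+U=2\sum_{n\geq2}\frac{n^2-1}{n^3}\im\bigl(\hat g_ne^{iny}\bigr)
  \geq\Bigl(\frac34\Bigl(\frac12-2\eta\Bigr)-\frac16\Bigr)|\hat g_2|
  \geq\frac1{8M}\qquad\text{at }y_1,y_2\ .
\end{align}

The theorem rests on two lemmas, whose proofs are postponed to the end of the
section. The first provides the steady solution.

\begin{lemma}
\label{l:steady}
If $\delta$ is small, then \eqref{eq:scaled} has a steady solution $w=-U'+z$,
where $z\in H^2$ is real, has zero mean, and satisfies
\begin{align*}
  \|z\|+\|u_z\|_{L^\infty}+\|\nabla z\|_{L^{5/2}}\lesssim\delta^{1/2}\ .
\end{align*}
\end{lemma}

The second concerns the Euler equation linearized at the shear flow. On the
space $L^2_0$ of complex functions with zero mean, and for $\re\lambda>0$, put
\begin{align*}
  K_0=-U''\pd_x\Delta^{-1}\ ,\qquad L_0=-U\pd_x-K_0\ ,\qquad
  R_0=(\lambda+U\pd_x)^{-1}\ ,\qquad T_0=K_0R_0\ .
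\end{align*}

\begin{lemma}
\label{l:contour}
There are absolute constants $\eta\in(0,\frac1{20}]$ and $\lambda_0,c_0>0$ such
that, if \eqref{eq:nearsin} holds, one can find a circle $\Gamma$ with center
$\lambda_0$ and radius at most $\lambda_0/2$ with two properties. First,
$\|(I+T_0)^{-1}\|\lesssim1$ for all $\lambda\in\Gamma$. Second, $L_0$ has at
least $c_0P^2-1$ linearly independent eigenfunctions with eigenvalues inside
$\Gamma$.
\end{lemma}

\begin{proof}[Proof of theorem \ref{thm:line}]
Take the solution of lemma \ref{l:steady}. For small $\delta$ we have
$\|z\|\leq\|U'\|/10$, which is \eqref{eq:close}. It remains to show that the
eigenvalues inside $\Gamma$ survive the addition of $z$ and of the viscosity.
We regard the linearized operator as a compact perturbation of a transport
operator, as is done in \cite{Vi,ABC}. For $0\leq s\leq1$ define
\begin{align*}
  K_s\theta&=K_0\theta+s\,u_\theta\cdot\nabla z\ ,&
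  L_s&=-U\pd_x-s\,u_z\cdot\nabla+s\eps\Delta-K_s\ ,\\
  R_s&=(\lambda+U\pd_x+s\,u_z\cdot\nabla-s\eps\Delta)^{-1}\ ,&
  T_s&=K_sR_s\ .
\end{align*}
Then $L_1$ is the linearization of \eqref{eq:scaled} at $w$, and
$(\lambda-L_s)R_s=I+T_s$.

Let $\lambda\in\Gamma$, so that $\re\lambda\geq\lambda_0/2$, and let
$\theta=R_sF$. The energy identity gives
$\|\theta\|+\sqrt{s\eps}\,\|\nabla\theta\|\lesssim\|F\|$. Moreover
\begin{align*}
  R_sF-R_0F=s\,R_0\dv\bigl(\eps\nabla\theta-\theta u_z\bigr)\ .
\end{align*}
On functions with wave number $\alpha$ in $x$, the operator $R_0$ is
multiplication by $(\lambda+i\alpha U)^{-1}$, whose derivative in $y$ is
$O(|\alpha|)$. So $R_0$ and its adjoint are bounded on $H^1$, and $R_0$ is
bounded on $H^{-1}$. Since $K_0$ maps $H^{-1}$ to $L^2$, we obtain
\begin{align*}
  \|K_0(R_s-R_0)\|\lesssim\sqrt{s\eps}+s\|u_z\|_{L^\infty}\ .
\end{align*}
Also $\|u_\theta\|_{L^{10}}\lesssim\|\theta\|$, so that
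$\|K_s-K_0\|\lesssim s\|\nabla z\|_{L^{5/2}}$. Altogether
\begin{align}
\label{eq:Tdiff}
  \|T_s-T_0\|\lesssim(s\delta)^{1/2}\ .
\end{align}
By lemma \ref{l:contour}, if $\delta$ is small then $I+T_s$ is invertible on
$\Gamma$, uniformly in $s$. As $R_s$ is analytic inside $\Gamma$, the spectral
projection of $L_s$ associated with $\Gamma$ is
\begin{align*}
  \Pi_s=\frac1{2\pi i}\oint_\Gamma R_s(I+T_s)^{-1}d\lambda
  =-\frac1{2\pi i}\oint_\Gamma R_sT_s(I+T_s)^{-1}d\lambda\ .
\end{align*}

The operators $T_s$ are compact, so $\Pi_s$ has finite rank. For $s>0$ all the
factors are continuous in $s$ in the operator norm. As $s\to0$ we have
$T_s\to T_0$ in norm by \eqref{eq:Tdiff}. We also have $R_s\to R_0$ strongly,
because
$R_sF-R_0F=sR_s(\eps\Delta-u_z\cdot\nabla)R_0F$ for trigonometric polynomials
$F$. Since $T_0$ is compact, $R_sT_s\to R_0T_0$ in norm. Thus $\Pi_s$ is
continuous in norm on $[0,1]$, and its rank is constant. The rank of $\Pi_0$ is
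at least $c_0P^2-1$, and $\Gamma$ lies in the right half-plane. This proves the
theorem.
\end{proof}

\begin{proof}[Proof of lemma \ref{l:steady}]
Because $p$ is primitive, each level set of $y\in\RR/2\pi\ZZ$ is a single
closed curve. Let $\av F(y)$ be the average of $F$ over this curve, and put
$[F]=\av{|F|^2}^{1/2}$. Note that $\av h=0$. By \eqref{eq:ab}, nonzero wave
numbers in $x$ are at least $P^{-2}$ in size. Hence
$[\pd_x^{-1}F]\leq P^2[F]$ whenever $\av F=0$. For $F$ with zero mean we shall
use the Poincar\'e inequality $\|F\|\leq P\|\nabla F\|$ and the standard
inequalities
\begin{align}
\label{eq:sob}
  \sup_y\,[F]^2\lesssim\|F\|\,\|\nabla F\|\ ,\qquad
  \|u_F\|_{L^\infty}\lesssim\|F\|^{15/16}\|\nabla F\|^{1/16}\ .
\end{align}

Split the unknown as $z=\zeta_0(y)+\zeta$, where $\av\zeta=0$. Put
$\varphi=\Delta^{-1}\zeta$ and $v=(-\varphi_y,\varphi_x)$. Then $u_z=(V,0)+v$,
where $V'=-\zeta_0$. For $0\leq\tau\leq1$ consider the equation
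\begin{align}
\label{eq:homotopy}
  \eps\Delta z=U\zeta_x-U''\varphi_x+\tau\,(u_z\cdot\nabla z-\eps h)\ .
\end{align}
For $\tau=1$ it says that $-U'+z$ is a steady solution. Applying
$(\eps\Delta)^{-1}$, we write it as $z=\mathcal K_\tau(z)$. The maps
$\mathcal K_\tau$ form a compact homotopy on the space of real $H^1$ functions
with zero mean, and they take values in $H^2$. Put
\begin{align*}
  Z=\|\zeta\|\ ,\qquad D=\|\nabla\zeta\|\ ,\qquad N=Z+\delta D\ ,
\end{align*}
and consider the bounded, open, convex set
\begin{align*}
  \Omega=\bigl\{z:\ N<\delta^{17/8},\ \ \|\zeta_0'\|<\delta^{9/8}\bigr\}\ .
\end{align*}

We shall show that, for small $\delta$, every solution of \eqref{eq:homotopy}
in the closure of $\Omega$ lies in $\Omega$. Granting this, the linear map
$I-\mathcal K_0$ is injective and has Leray-Schauder degree $\pm1$ on $\Omega$.
The degree does not depend on $\tau$, so there is a solution $z\in\Omega$ for
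$\tau=1$. It satisfies $\|z\|+\|u_z\|_{L^\infty}\lesssim\|\nabla z\|\leq2\delta^{9/8}$,
and \eqref{eq:homotopy} gives $\eps\|\Delta z\|\lesssim\delta^{9/8}$. Hence
\begin{align*}
  \|\nabla z\|_{L^{5/2}}\lesssim\|\nabla z\|^{4/5}\|\Delta z\|^{1/5}
  \lesssim\delta^{9/8-3/5}\leq\delta^{1/2}\ ,
\end{align*}
and the lemma follows.

So let $z$ be a solution in the closure of $\Omega$. Put $S=\sup_y[\nabla\varphi]$.
By \eqref{eq:sob} and the inequality $\|\nabla\varphi\|^2\leq\|\varphi\|Z$,
\begin{align}
\label{eq:S}
  S\lesssim\|\varphi\|^{1/4}Z^{3/4}\lesssim Z\ .
\end{align}
Averaging \eqref{eq:homotopy} in $x$ gives
$\eps\zeta_0''=\tau\av{\varphi_x\zeta}'$. Since $\zeta_0'$ has zero mean,
\begin{align*}
  \|\zeta_0'\|\leq\eps^{-1}SZ\lesssim\delta^{-3}\delta^{17/4}=\delta^{5/4}\ .
\end{align*}
For small $\delta$ this gives $\|\zeta_0'\|<\delta^{9/8}$. It remains to
estimate $N$.

The part of \eqref{eq:homotopy} with zero average in $x$ is
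\begin{align}
\label{eq:wave}
  U\zeta_x-U''\varphi_x=\eps\Delta\zeta+\tau\,(\eps h-V\zeta_x-F)\ ,\qquad
  F=\zeta_0'\varphi_x+v\cdot\nabla\zeta-\av{v\cdot\nabla\zeta}\ .
\end{align}
By \eqref{eq:sob}, $\|v\|_{L^\infty}\lesssim\delta^{-1/16}N\leq\delta^{33/16}$.
Together with \eqref{eq:S} and the bound on $\zeta_0'$, this gives
\begin{align}
\label{eq:nonlin}
  \|F\|\lesssim\delta^{17/16}N\ ,\qquad\|V\|_{L^\infty}\lesssim\delta^{9/8}\ .
\end{align}
Put
\begin{align*}
  E=\delta D+\delta^{1/16}N+\delta^{5/2}\ ,\qquad B=N+\delta^{5/2}\ ,\qquad
  Y=(ZE)^{1/2}+E\ .
\end{align*}
Each of $Z$, $S$, $E$ and $Y$ is $\lesssim B$. Apply $\pd_x^{-1}$ to
\eqref{eq:wave}, multiply by a function $\theta\in H^1$, and integrate the
viscous term by parts once. Using \eqref{eq:nonlin} we obtain
\begin{align}
\label{eq:test}
  \Bigl|\int(U\zeta-U''\varphi)\,\theta\Bigr|\lesssim
  E\Bigl(\delta^2\|\nabla\theta\|+\delta^{1/2}\int[\theta]+\delta\|\theta\|\Bigr)\ .
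\end{align}
We use this inequality three times, and then return to \eqref{eq:wave}.

\medskip\noindent\emph{Step 1: the stream function near the zeros of $U$.}
Let $0\leq\chi(y)\leq1$ be equal to $1$ for $|y-y_j|\leq\delta$ and to $0$ for
$|y-y_j|\geq2\delta$, with $|\chi'|\leq2/\delta$. On its support
$|U|\lesssim\delta$, and $U''\geq1/(16M)$ by \eqref{eq:convex}. By
\eqref{eq:sob}, $\|\chi\zeta\|^2\lesssim\delta ZD\leq ZE$. For
$\theta=\chi^2\varphi$ we have
\begin{align*}
  \|\nabla\theta\|\lesssim Z+\delta^{-1}\|\chi\varphi\|\ ,\qquad
  \int[\theta]\lesssim\delta^{1/2}\|\chi\varphi\|\ .
\end{align*}
So \eqref{eq:test} yields
\begin{align*}
  \|\chi\varphi\|^2\lesssim\delta(ZE)^{1/2}\|\chi\varphi\|
  +\delta^2EZ+\delta E\|\chi\varphi\|\ ,
\end{align*}
that is, $\|\chi\varphi\|\lesssim\delta Y$. Thus $[\varphi]\lesssim\delta^{1/2}Y$
at some point within distance $\delta$ of $y_j$. The function $[\varphi]$ has
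Lipschitz constant at most $S$. Hence, for all $y$,
\begin{align}
\label{eq:trace}
  [\varphi](y)\lesssim\delta^{1/2}Y+\bigl(\delta+|U(y)|\bigr)S\ .
\end{align}

\medskip\noindent\emph{Step 2: the stream function elsewhere.}
Put $\rho=\delta^{1/2}$. By \eqref{eq:trace}, $[\varphi]\lesssim(\rho+|U|)B$.
Now let $0\leq\chi(y)\leq1$ be equal to $0$ where $|U|\leq\rho$ and to $1$ where
$|U|\geq2\rho$, with $|\chi'|\lesssim1/\rho$. Put $q=\chi\varphi$ and
$\theta=\chi^2\varphi/U$. Integration by parts gives
\begin{align*}
  \int q_x^2\leq\int U^2\Bigl|\nabla\frac qU\Bigr|^2
  =\int\Bigl(|\nabla q|^2+\frac{U''}Uq^2\Bigr)
  =\int\chi'^2\varphi^2-\int(U\zeta-U''\varphi)\,\theta\ .
\end{align*}
The set where $|U|\leq2\rho$ has measure $\lesssim\rho$, so the first term on
the right is $\lesssim\rho B^2$. We have $\|\theta\|\lesssim B$ and
$\|\nabla\theta\|\lesssim B/\rho$, so by \eqref{eq:test} the second term is
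also $\lesssim\rho B^2$ in absolute value. Finally $\|q\|\leq P^2\|q_x\|$ and
$\|(1-\chi)\varphi\|\lesssim\rho B$. Recalling \eqref{eq:S}, we conclude that
\begin{align}
\label{eq:phi}
  \|\varphi\|\lesssim\delta^{1/4}B\ ,\qquad S\lesssim\delta^{1/16}B\leq E\ .
\end{align}

\medskip\noindent\emph{Step 3: the vorticity.}
Put $W=(U^2+\delta^2)^{1/2}$ and $\theta=U\zeta/W^2$. Since
$\|1/W\|\lesssim\delta^{-1/2}$,
\begin{align*}
  \delta^2\|\nabla\theta\|+\delta^{1/2}\int[\theta]+\delta\|\theta\|
  \lesssim Z+\delta D\leq Z+E\ .
\end{align*}
By \eqref{eq:trace} and \eqref{eq:phi}, $\|\varphi/W\|\lesssim Y+S\lesssim Y$.
By \eqref{eq:sob}, $\int\delta^2\zeta^2/W^2\lesssim\delta ZD\leq ZE$.
Therefore
\begin{align*}
  Z^2=\int\frac{\delta^2\zeta^2}{W^2}+\int U''\varphi\,\theta
  +\int(U\zeta-U''\varphi)\,\theta
  \lesssim Z^{3/2}E^{1/2}+ZE+E^2\ .
\end{align*}
This gives $Z\lesssim E$, and so $B\lesssim E$. For small $\delta$ the term
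$\delta^{1/16}N$ in $E$ can be absorbed, and we obtain
\begin{align}
\label{eq:B}
  B\lesssim\delta D+\delta^{5/2}\ .
\end{align}

\medskip\noindent\emph{Step 4: the gradient of the vorticity.}
Here we use the fact that $U''$ has the same sign at both zeros. By
\eqref{eq:nearsin} and \eqref{eq:convex}, $U''\geq1/(8M)-C|U|$ everywhere. So
there is a positive constant $\kappa\lesssim1$ with $U''+\kappa U^2\geq1/(16M)$.
Put
\begin{align*}
  a=\frac1{U''+\kappa U^2}\ ,\qquad b=\kappa Ua\ ,\qquad\theta=a\zeta+b\varphi\ .
\end{align*}
Then $aU''+bU=1$, the function $a$ is positive, and
$\|1/a\|_{L^\infty}+\|a\|_{C^2}+\|b\|_{C^2}\lesssim1$. The function $\theta$
interpolates between the two classical multipliers $\zeta/U''$ and $\varphi/U$
of Rayleigh's theory. It annihilates the left side of \eqref{eq:wave}:
\begin{align*}
  \int(U\zeta_x-U''\varphi_x)\,\theta=-\int(aU''+bU)\,\varphi_x\zeta
  =-\int\varphi_x\Delta\varphi=0\ .
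\end{align*}
Also $\int V\zeta_x\theta=-\int Vb\,\zeta\varphi_x$ and
$\int h\theta=\int(\Delta(ah)+bh)\varphi$. Multiplying \eqref{eq:wave} by
$\theta$ and using \eqref{eq:nonlin}, we thus find
\begin{align*}
  \eps D^2\lesssim\eps DZ+\eps\|\varphi\|+\delta^{17/16}N^2\ .
\end{align*}
Divide by $\delta$ and use \eqref{eq:phi}. The result is
$\delta^2D^2\lesssim\delta^{1/16}B^2+\delta^{9/4}B$. With \eqref{eq:B} this
gives
\begin{align*}
  B^2\lesssim\delta^{1/16}B^2+\delta^{9/4}B+\delta^5\ .
\end{align*}
For small $\delta$ it follows that $N\leq B\lesssim\delta^{9/4}$, and hence
that $N<\delta^{17/8}$. So $z\in\Omega$, as claimed.
\end{proof}

\begin{proof}[Proof of lemma \ref{l:contour}]
The space $L^2_0$ is the orthogonal sum of the subspaces spanned by the modes
in one coset $k+\ZZ p$. We call them sectors. They are invariant under $L_0$
and $T_0$, and they are labelled by the integer $\alpha P^2$ of \eqref{eq:ab}.
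In the sector $\alpha=0$ we have $T_0=0$. Any other sector consists of the
functions $e^{i(\alpha x+\beta y)}F(y)$ with $F$ of period $2\pi$, where we may
take $|\beta|\leq\frac12$. There $T_0$ acts as
\begin{align*}
  TF=i\alpha U''\bigl(\alpha^2-(\pd_y+i\beta)^2\bigr)^{-1}\frac Fm\ ,\qquad
  m=\lambda+i\alpha U\ .
\end{align*}
This operator is of trace class. Its determinant $d(\lambda)=\det(I+T)$ is
analytic for $\re\lambda>0$, tends to $1$ as $\re\lambda\to\infty$, and
vanishes exactly at the eigenvalues of $L_0$ in the sector. These formulas
make sense for all real $\alpha\neq0$ and $\beta$.

\medskip\noindent\emph{Unstable sectors.}
First let $\alpha=\frac12$, $\beta=0$ and $U=\sin y$. We recall the continued
fraction argument of \cite{MeSi} (see also \cite{FSV}). Put
$e_n=1-(\frac14+n^2)^{-1}$ and $a_n=4\lambda/e_n$. The function
$\sum_n e_n^{-1}f_ne^{i(x/2+ny)}$ is an eigenfunction with eigenvalue
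$\lambda$ if
\begin{align*}
  a_nf_n=f_{n+1}-f_{n-1}\ ,\qquad n\in\ZZ\ .
\end{align*}
For $\lambda>0$ we have $a_0=-4\lambda/3$, $a_1=20\lambda$, and
$a_n\geq4\lambda$ for $n\geq1$. The continued fractions
$r_n=1/(a_n+r_{n+1})$, $n\geq1$, converge to positive continuous functions of
$\lambda$, and $r_nr_{n+1}\leq(1+16\lambda^2)^{-1}$. Set $f_0=1$, and for
$n\geq1$ set $f_n=-r_nf_{n-1}$ and $f_{-n}=(-1)^nf_n$. This sequence decays
exponentially and satisfies the equations with $n\neq0$. The equation with
$n=0$ is $r_1=2\lambda/3$. Since
\begin{align*}
  \frac{4\lambda}{1+80\lambda^2}\leq r_1\leq\frac1{20\lambda}\ ,
\end{align*}
it has a root $\lambda_0>0$.

The determinant depends continuously on $\alpha$, $\beta$ and $U\in C^2$,
locally uniformly in $\lambda$. By Hurwitz's theorem there is an
$\eta\in(0,\frac1{20}]$ such that $d$ has a zero in
$|\lambda-\lambda_0|<\lambda_0/4$ whenever \eqref{eq:nearsin} holds,
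$|\alpha-\frac12|\leq\eta$ and $|\beta|\leq\eta$. This fixes $\eta$. By
\eqref{eq:ab}, the last two conditions say that $k$ lies in a certain square of
side $2\eta P$. Such a square contains at least $c_0P^2-1$ lattice points, with
$c_0=\eta^2/2$, and they belong to different sectors. So every circle with
center $\lambda_0$ and radius between $\lambda_0/4$ and $\lambda_0/2$ has the
second property of the lemma.

\medskip\noindent\emph{Large and small $\alpha$.}
From now on $|\lambda-\lambda_0|\leq\lambda_0/2$. If $|\alpha|\geq8/\lambda_0$,
then $\|T\|\leq2/(|\alpha|\re\lambda)\leq\frac12$.

If $0<|\alpha|\leq\lambda_0/20$, then $\re(m^2/\lambda^2)\geq\frac12$. Suppose
that $(I+T_0)F=F_1$ in such a sector. Following Howard \cite{Ho}, define $\psi$
by $\Delta(m\psi)=F/m$. Then
\begin{align*}
  F_1=F-m''m\psi=\dv(m^2\nabla\psi)\ .
\end{align*}
Multiplying by $\bar\psi/\lambda^2$ and using $\|\psi\|\leq P\|\nabla\psi\|$, we
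get $\|\psi\|\lesssim\|F_1\|$, and hence $\|F\|\lesssim\|F_1\|$. Since $T$ is
compact, $I+T$ is invertible and $\|(I+T)^{-1}\|\lesssim1$.

\medskip\noindent\emph{The remaining sectors.}
There are at most $CP^2$ of them, and in each the trace norm satisfies
$\|T\|_1\leq C/\re\lambda$ on the whole right half-plane. Here and below the
constants are absolute. We use the standard bounds (see \cite{GK})
\begin{align}
\label{eq:det}
  |d(\lambda)-1|\leq e^{\|T\|_1}-1\ ,\qquad
  \|(I+T)^{-1}\|\leq\frac{e^{\|T\|_1}}{|d(\lambda)|}\ .
\end{align}
The analytic functions on the right half-plane with
$|d-1|\leq e^{C/\re\lambda}-1$ form a compact family which does not contain the
zero function. Hence each of them has at most $n_0$ zeros $\lambda_j$, counted
with multiplicity, in the disc $|\lambda-\lambda_0|\leq2\lambda_0/3$, where
$n_0$ is absolute. By the maximum principle, the quotients
$d(\lambda)/\prod_j(\lambda-\lambda_j)$ are locally uniformly bounded. No limit
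of such quotients vanishes identically, so by Hurwitz's theorem no limit has a
zero in the interior of this disc. It follows that
\begin{align*}
  |d(\lambda)|\geq c\prod_j|\lambda-\lambda_j|\qquad\text{for }
  |\lambda-\lambda_0|\leq\lambda_0/2\ .
\end{align*}
These sectors have at most $Cn_0P^2$ zeros $\lambda_j$ in all. We can therefore
choose the radius of $\Gamma$ between $\lambda_0/4$ and $\lambda_0/2$ so that
$\Gamma$ is at distance at least $cP^{-2}$ from every one of them. Then
\eqref{eq:det} gives $\|(I+T)^{-1}\|\leq CP^{2n_0}\lesssim1$ on $\Gamma$.
\end{proof}

\section{Proofs of Theorems \ref{thm:generic} and \ref{thm:random}}
\label{sec:generic}

Both proofs use the following remark. If $p$ and $p'$ are not parallel, then
$\Delta^{-1}g^{(p)}$ and $\Delta^{-1}g^{(p')}$ are orthogonal. When they are
nonzero, no $\omega$ can satisfy \eqref{eq:close} for both. So different lines
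give different steady solutions in theorem \ref{thm:line}.

\begin{proof}[Proof of theorem \ref{thm:generic}]
Let $\mathcal O_n$ be the set of $g\in X$ which satisfy assumption
\ref{a:line} for at least $n$ pairwise nonparallel vectors $p$ with
$c_0|p|^2-1\geq n$. The inequalities of that assumption are strict, and both
sides are continuous in $\|\cdot\|_*$. So $\mathcal O_n$ is open.

To see that it is dense, take a trigonometric polynomial $g$. Choose $n$
pairwise nonparallel primitive vectors $p$ with $c_0|p|^2-1\geq n$, all longer
than every wave vector of $g$. For each of them set $g_p=t$ and
$g_{2p}=i\eta t/4$, with the conjugate values at $-p$ and $-2p$. For $t>0$ the
new force lies in $\mathcal O_n$, and it tends to $g$ as $t\to0$.

The first assertion now follows from theorem \ref{thm:line}. By Baire's theorem
$\bigcap_n\mathcal O_n$ is a dense $G_\delta$ set, and the second assertion
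follows from \eqref{eq:index}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:random}]
Since $r>4$, the expectation of $\|g\|_*$ is finite, and so $\|g\|_*<\infty$
almost surely. For a primitive $p$ let $\mathcal E_p$ be the event that
\begin{align*}
  |\xi_p|>\frac4\eta\ ,\quad1<|\xi_{2p}|<2\ ,\quad
  \im\bigl(\xi_{2p}\,\bar\xi_p^{\,2}\bigr)>\frac12|\xi_{2p}||\xi_p|^2\ ,\quad
  \sum_{n\geq3}\Bigl(\frac2n\Bigr)^4|\xi_{np}|<\frac14\ .
\end{align*}
Its probability does not depend on $p$. It is positive, because a far tail of
the series is small with positive probability and is independent of the
finitely many other variables. Events which belong to different lines are
independent. We have $\sigma(2t)\leq\sigma(t)$ and
$\sigma(nt)\leq(2/n)^4\sigma(2t)$ for $n\geq3$. So if $p$ is longer than the
wave vectors of $g^0$, the event $\mathcal E_p$ implies assumption
\ref{a:line}, together with $|g_{2p}|\geq\sigma(2|p|)$.

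Primitive vectors have positive density in $\ZZ^2$. For large $R$ there are
thus at least $cR^2$ lines $\ZZ p$ with $R/2\leq|p|\leq R$. By Hoeffding's
inequality and the Borel-Cantelli lemma, almost surely $\mathcal E_p$ occurs
for at least $c'R^2$ of them, for all large integers $R$. Here $c$ and $c'$ are
absolute. For each such $p$ and large $R$,
\begin{align*}
  M\leq2+R+\frac{1+\|g\|_*}{\sigma(2R)}\leq\sigma(2R)^{-2}\ ,
\end{align*}
since $\sigma(2R)=O(R^{-4})$. If $\nu\leq\sigma(2R)^{2C_0}$, theorem
\ref{thm:line} gives at least $c'R^2$ steady solutions of index at least
$c_0R^2/4-1$. The bounds on the dimension follow from \eqref{eq:index} on
taking the largest admissible $R$.
\end{proof}

\section{The setting with nonzero mean velocity}
\label{sec:mean}

The mean velocity is conserved by \eqref{eq:NS}, and we now fix it to be
$(0,1)$. Then \eqref{eq:vort} holds with
$u=(0,1)+\nabla^\perp\Delta^{-1}\omega$. There is again a global attractor,
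which we denote by $\Att'(\nu,f)$, and \eqref{eq:index} remains true. In this
section $(x,y)=(x_1,x_2)$, and $\av{\cdot}$ is the average over $y$.

The instabilities found above take place on scales which are present in the
force. With a mean flow this is no longer necessary, and the dimension grows
like a power of $1/\nu$ even for a trigonometric polynomial.

\begin{theorem}
\label{thm:mean}
Let $f=(F(y),0)$, where $F$ is smooth, $\av F=0$ and $\av{F^3}\neq0$. For
instance, let $F=\cos y+\cos2y$. Then there is a $c>0$ such that, for all
sufficiently small $\nu$,
\begin{align*}
  \dim\Att'(\nu,f)\geq c\,\nu^{-1/2}\ .
\end{align*}
\end{theorem}

In the frame which moves with the mean flow, this is a fluid with zero mean
velocity driven by the time-periodic force $(F(y+t),0)$. For a trigonometric
polynomial $F$, this force satisfies all three assumptions of \cite{MaSi}.

\begin{proof}[Proof of theorem \ref{thm:mean}]
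The field $(U(y),1)$ is a steady solution if $U'-\nu U''=F$ and $\av U=0$. As
$\nu\to0$, the function $U$ converges in $C^\infty$ to the primitive $U_0$ of
$F$ with zero mean. The linearized operator is
\begin{align*}
  L=-U\pd_x-\pd_y+U''\pd_x\Delta^{-1}+\nu\Delta\ .
\end{align*}
Let $\Phi$ be a periodic primitive of $U$. For integers $k\geq1$ and $l$ we look
for an eigenfunction of the form $e^{i(kx+ly-k\Phi(y))}z(y)$, with eigenvalue
$-il+\mu$. Put
\begin{align*}
  s=\frac lk\ ,\qquad\xi=s-U\ ,\qquad q=1+\xi^2\ ,\qquad J=2\xi\pd_y+\xi'\ .
\end{align*}
The operator $-\Delta$ acts on $z$ as
\begin{align*}
  H=k^2-(\pd_y+ik\xi)^2=k^2q-ikJ-\pd_y^2\ ,
\end{align*}
and $\|H^{-1}\|\leq k^{-2}$ on $L^2$. The eigenvalue problem becomes
$(A+B)z=\mu z$, where
\begin{align*}
  A=-\pd_y+\nu\pd_y^2\ ,\qquad B=-ikU''H^{-1}+i\nu kJ-\nu k^2q\ .
\end{align*}
We suppose that $s$ lies in a fixed compact interval, that $k$ is large, and
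that $\nu k^4\leq1$. All error terms below are uniform under these conditions.
In particular $B$ has norm $O(k^{-1})$ as an operator from $H^1$ to $L^2$.

Let $Q$ be the projection which removes the mean. The eigenvalues of $A$ are
$-in-\nu n^2$. So for $|\mu|\leq\frac12$ the operator $(\mu-A)^{-1}$ is
uniformly bounded from $QL^2$ to $QH^1$. For large $k$ the same is true of
$(\mu-A-QB)^{-1}$. The function $z=1+(\mu-A-QB)^{-1}QB1$ is an eigenfunction
provided that
\begin{align}
\label{eq:mu}
  \mu=\av{B1}+\bigl\langle B(\mu-A-QB)^{-1}QB1\bigr\rangle\ .
\end{align}
The right side is analytic in $\mu$ and is $O(k^{-1})$. By Rouch\'e's theorem,
\eqref{eq:mu} has a root $\mu=O(k^{-1})$.

We compute its real part. For $\psi$ in a bounded subset of $C^\infty$,
\begin{align}
\label{eq:Hinv}
  H^{-1}\psi=\frac\psi{k^2q}+\frac i{k^3q}J\Bigl(\frac\psi q\Bigr)+O(k^{-4})
  \qquad\text{in }L^2\ ,
\end{align}
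because $H$ applied to the first two terms gives $\psi+O(k^{-2})$. In
particular $B\psi=-ik^{-1}r\psi+O(k^{-2})$, where $r=U''/q$. In the last term of
\eqref{eq:mu} we may replace $(\mu-A-QB)^{-1}$ by $(-A)^{-1}$, and $B1$ by
$-ik^{-1}r$, with an error $O(k^{-3})$. Since
$(-A)^{-1}Qr=\pd_y^{-1}Qr+O(\nu)$ in $H^1$, this term equals
\begin{align*}
  -k^{-2}\av{r\,\pd_y^{-1}Qr}+O(k^{-3})=O(k^{-3})\ .
\end{align*}
For the first term of \eqref{eq:mu} we use \eqref{eq:Hinv} with $\psi=1$,
together with $q^{-1}J(q^{-1})=(\xi/q^2)'$ and $\av{J1}=0$. After an integration
by parts we obtain
\begin{align}
\label{eq:remu}
  \re\mu=\frac{\gamma_U(s)}{k^2}-\nu k^2\av q+O(k^{-3})\ ,\qquad
  \gamma_U(s)=-\Bigl\langle\frac{U'''\,(s-U)}{(1+(s-U)^2)^2}\Bigr\rangle\ .
\end{align}

We have $\av{U_0'''}=\av{U_0'''U_0}=0$ and
$\av{U_0'''U_0^2}=\av{(U_0')^3}=\av{F^3}$. Expanding in powers of $U_0$, we find
\begin{align*}
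  \gamma_{U_0}(s)=-6\av{F^3}s^{-5}+O(s^{-6})\qquad\text{as }|s|\to\infty\ .
\end{align*}
So there are a compact interval $I$ of positive length and a $\gamma_0>0$ such
that $\gamma_U\geq\gamma_0$ on $I$ for all small $\nu$. By \eqref{eq:remu},
there are constants $k_0$ and $c'>0$ such that $\re\mu>0$ and $|\mu|<\frac12$
whenever
\begin{align*}
  k_0\leq k\leq c'\nu^{-1/4}\ ,\qquad l/k\in I\ .
\end{align*}
For small $\nu$ there are at least $c\nu^{-1/2}$ such pairs $(k,l)$.
Eigenfunctions with different $k$ are orthogonal, and for a fixed $k$ the
eigenvalues $-il+\mu$ are distinct. The index of the steady solution is
therefore at least $c\nu^{-1/2}$, and \eqref{eq:index} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, Non-uniqueness of Leray
solutions of the forced Navier-Stokes equations, \emph{Ann. of Math.} 196
(2022), 415--455.

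\bibitem{Ar} V. I. Arnold, Kolmogorov's hydrodynamic attractors, \emph{Proc.
Roy. Soc. London Ser. A} 434 (1991), 19--22.

\bibitem{AK} V. I. Arnold and B. A. Khesin, \emph{Topological Methods in
Hydrodynamics}, Springer, 1998.

\bibitem{BV} A. V. Babin and M. I. Vishik, Attractors of partial differential
evolution equations and estimates of their dimension, \emph{Russian Math.
Surveys} 38:4 (1983), 151--213.

\bibitem{Ca} M. Cadiot, The Navier-Stokes equations are chaotic,
arXiv:2612.09214 (2026).

\bibitem{CFT} P. Constantin, C. Foias and R. Temam, On the dimension of the
attractors in two-dimensional turbulence, \emph{Physica D} 30 (1988), 284--296.

\bibitem{FT} C. Foias and R. Temam, Structure of the set of stationary
solutions of the Navier-Stokes equations, \emph{Comm. Pure Appl. Math.} 30
(1977), 149--164.

\bibitem{FSV} S. Friedlander, W. Strauss and M. Vishik, Nonlinear instability
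in an ideal fluid, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 14
(1997), 187--209.

\bibitem{GK} I. C. Gohberg and M. G. Krein, \emph{Introduction to the Theory of
Linear Nonselfadjoint Operators}, Amer. Math. Soc., 1969.

\bibitem{Ho} L. N. Howard, Note on a paper of John W. Miles, \emph{J. Fluid
Mech.} 10 (1961), 509--512.

\bibitem{Liu} V. X. Liu, A sharp lower bound for the Hausdorff dimension of the
global attractors of the 2D Navier-Stokes equations, \emph{Comm. Math. Phys.}
158 (1993), 327--339.

\bibitem{Mar} C. Marchioro, An example of absence of turbulence for any
Reynolds number, \emph{Comm. Math. Phys.} 105 (1986), 99--106.

\bibitem{MaSi} J. C. Mattingly and Ya. G. Sinai, An elementary proof of the
existence and uniqueness theorem for the Navier-Stokes equations, \emph{Commun.
Contemp. Math.} 1 (1999), 497--516.

\bibitem{MeSi} L. D. Meshalkin and Ya. G. Sinai, Investigation of the stability
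of a stationary solution of a system of equations for the plane movement of an
incompressible viscous liquid, \emph{J. Appl. Math. Mech.} 25 (1961),
1700--1705.

\bibitem{Te} R. Temam, \emph{Infinite-Dimensional Dynamical Systems in
Mechanics and Physics}, second edition, Springer, 1997.

\bibitem{Vi} M. Vishik, Instability and non-uniqueness in the Cauchy problem
for the Euler equations of an ideal incompressible fluid, Part I,
arXiv:1805.09426 (2018).

\bibitem{Yu} V. I. Yudovich, Example of the generation of a secondary
stationary or periodic flow when there is loss of stability of the laminar flow
of a viscous incompressible fluid, \emph{J. Appl. Math. Mech.} 29 (1965),
527--544.

\end{thebibliography}

\end{document}
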